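\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}

\title{Deformations of Analytic Twist Maps and Riemannian Tori Preserving All Actions and Lyapunov Exponents}
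\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every real-analytic exact symplectic map of the annulus with a KAM circle belongs to an analytic family along which \emph{all} periodic orbits keep their actions and Lyapunov exponents. Under nonintegrability assumptions, which we verify for the Chirikov standard map and for generic analytic billiards, the members of the family are not conjugate. This answers in the negative a question of Guillemin and Melrose, for the full spectrum and in the analytic category.

Such deformations also exist among analytic Riemannian metrics on the two-torus. The lengths and Poincar\'e maps of all closed geodesics therefore do not determine the geodesic flow up to $\CC^1$ conjugacy. The proof cuts the complexified phase space along invariant tori with complex rotation numbers and reglues it with a twist.
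\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\T=\R/\Z$, let $Y\subset\R$ be an open interval containing $0$, and equip $\A=\T\times Y$ with the form $\lambda=y\,dx$. A diffeomorphism $F$ of $\A$ isotopic to the identity is \emph{exact symplectic} if $F^*\lambda-\lambda=dS$ for some \emph{generating function} $S$. It is a \emph{twist map} if moreover $\partial_y(x\circ F)>0$. The basic examples are convex billiard maps and the \emph{standard map}
\begin{equation}\label{eq:std}
 (x,y)\longmapsto(x+y+K\sin2\pi x,\ y+K\sin 2\pi x).
\end{equation}
The \emph{action} of a $q$-periodic orbit is the sum of $S$ over the orbit. Its \emph{multipliers}, which encode its Lyapunov exponent, are the eigenvalues of $dF^q$.

An \emph{isospectral deformation} of $F$ is a family $(F_\tau,S_\tau)$, jointly real-analytic in the point and in $\tau$, with $F_0=F$ and the following property. Every periodic orbit of $F$ continues analytically in $\tau$ with constant period, rotation number, action and multipliers, and these continuations give all the periodic orbits of $F_\tau$.

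\begin{theorem}\label{thm:1}
For every sufficiently small $K\ne0$, the standard map has an isospectral deformation through twist maps $(F_\tau)_{|\tau|\le1}$ in which each analytic conjugacy class occurs for at most countably many $\tau$. The same is true of the billiard map of a Baire generic analytic strongly convex table.

For almost every small $K$, the deformation of the standard map can be chosen so that each $\CC^1$ conjugacy class occurs only on a set of parameters of Hausdorff dimension zero.
\end{theorem}

The maps $F_\tau$ are not claimed to be standard maps or billiard maps. For geodesic flows, however, the deformation stays in the geometric class.

\begin{theorem}\label{thm:2}
Arbitrarily close to the flat metric on $\T^2$ there are analytic families $(g_\tau)$ of real-analytic Riemannian metrics with the following properties. The closed geodesics of the metrics $g_\tau$ correspond bijectively to one another, with the same homotopy classes, the same lengths and analytically conjugate Poincar\'e maps. Each $\CC^1$ conjugacy class of geodesic flows occurs only on a set of parameters of Hausdorff dimension zero.
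\end{theorem}

Both results are special cases of the three theorems below. A \emph{KAM circle} of an analytic map $F$ is an invariant circle $C$ near which there are analytic symplectic coordinates $(\theta,r)$ such that $C=\{r=0\}$,
\[
 F(\theta,0)=(\theta+\omega,0)\ \text{ with $\omega$ Diophantine},\qquad \int_\T\partial_r(\theta\circ F)(\theta,0)\,d\theta\ne0 .
\]
The circle may be contractible.

\begin{theorem}\label{thm:maps}
Let $F$ be a real-analytic exact symplectic map of $\A$ with a KAM circle $C$. Then $F$ has an isospectral deformation $(F_\tau)_{|\tau|\le1}$ with analytic invariant circles $C_\tau$ and analytic symplectic diffeomorphisms
\[
 h_\tau:\A\setminus C\to\A\setminus C_\tau,\qquad h_\tau\circ F=F_\tau\circ h_\tau,\qquad h_0=\id,
\]
depending analytically on $\tau$. The family can be chosen in any strong $\CC^1$ neighbourhood of $F$. In particular, it can be chosen to consist of twist maps if $F$ is one.
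\end{theorem}

Let $M$ be the unit cotangent bundle of an analytic metric $g$ on $\T^2$. A \emph{KAM torus} is an analytic invariant torus $\CL\subset M$ which projects diffeomorphically onto $\T^2$, and on which the geodesic flow is analytically conjugate to a linear flow of Diophantine slope $\omega$. We write $-\CL$ for the torus of opposite covectors.

\begin{theorem}\label{thm:metrics}
Let $g$ be a real-analytic metric on $\T^2$ with a KAM torus $\CL$. Then there is an analytic family of metrics $(g_\tau)_{|\tau|<\tau_0}$, with $g_0=g$, unit cotangent bundles $M_\tau$ and invariant tori $\CL_\tau$ of slope $\omega$, and there are analytic diffeomorphisms
\[
 h_\tau:M\setminus(\CL\cup-\CL)\to M_\tau\setminus(\CL_\tau\cup-\CL_\tau),\qquad h_0=\id,
\]
which depend analytically on $\tau$ and preserve the Liouville forms. In particular, they conjugate the geodesic flows.
\end{theorem}

The conjugacy $h_\tau$ jumps by a translation across the invariant set. By analogy with hyperbolic geometry, we call these families \emph{earthquakes}.

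To state when they are nontrivial, let $f$ be the germ of $F$ along $C$. For a flow, let $f$ be the return map to an annulus transverse to the flow that meets $\CL$ in a circle $C$ with rotation number $\omega$. Let $p_n/q_n$ be the convergents of $\omega$, and let $\nu_n$ be the number of $(p_n,q_n)$-periodic orbits of $f$ near $C$. A periodic point of period $q$ is \emph{isolated} if it is an isolated fixed point of $f^q$.

\begin{theorem}\label{thm:nontrivial}
The families constructed in Theorems~\ref{thm:maps} and~\ref{thm:metrics} have the following properties.
\begin{enumerate}[\rm(1)]
\item Suppose that isolated periodic points of $f$ accumulate on $C$ from both sides. Then on no interval around $\tau=0$ is the deformation induced by a continuous family of topological conjugacies starting at the identity.
\item In the case of maps, suppose that each component of $\A\setminus C$ contains a transverse homoclinic point. Then each analytic conjugacy class occurs for at most countably many $\tau$.
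\item Suppose that
\begin{equation}\label{eq:R}
 \frac{\log q_{n+1}}{\log q_n}\to1\qquad\text{and}\qquad\frac{\log\nu_n}{\log q_n}\to0 .
\end{equation}
Then each locally bi-Lipschitz conjugacy class occurs only on a set of parameters of Hausdorff dimension zero. This holds both globally and for the germs along $C_\tau$ or $\CL_\tau$.
\end{enumerate}
\end{theorem}

Part (1) applies to every standard map with a nonconstant trigonometric polynomial potential and a KAM circle, with no smallness assumption (Lemma~\ref{lem:isolated}). The hypothesis in (2) is open. The first condition in \eqref{eq:R} holds for almost every $\omega$.

Section~\ref{sec:outline} outlines the proofs. The main technical tool is constructed in Section~\ref{sec:sect}. Theorems~\ref{thm:maps}, \ref{thm:metrics} and~\ref{thm:nontrivial} are proved in Sections~\ref{sec:maps}, \ref{sec:metrics} and~\ref{sec:nontrivial}, and the examples are treated in Section~\ref{sec:examples}.

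\section{Motivation and background}

\paragraph{The question of Guillemin and Melrose.}
Guillemin and Melrose \cite{GM} asked whether the actions and multipliers of the periodic orbits determine an exact symplectic map up to symplectic conjugacy, at least locally; we follow the formulation in \cite[Section 2]{Li}. The starting point of this paper is the work of Li \cite{Li}. There, analytic standard maps are deformed so as to preserve either the actions or the Lyapunov exponents along one sparse sequence of periodic orbits accumulating on an invariant curve. Earlier, Buhovsky and Kaloshin \cite{BK} found pairs of smooth billiard tables sharing the lengths of a sequence of orbits. These results concern a part of the spectrum. Theorem~\ref{thm:1} preserves all of it, including Mather's beta function, at the price of allowing general twist maps.

\paragraph{Rigidity results.}
For hyperbolic systems, periodic data are typically complete invariants. The marked length spectrum determines a negatively curved surface \cite{Croke,Otal}, and isospectral deformations of Anosov Hamiltonian flows are trivial \cite{GK,LMM}. Rigidity is also known for symmetric, nearly circular billiards \cite{DKW}. For analytic systems in the KAM regime, recent work shows that the beta function is quasianalytic \cite{FKT} and can locally determine the potential in finite-dimensional families of standard maps \cite{Helfter}. Our theorems show that analyticity nevertheless does not allow the periodic orbits to detect how the two sides of a KAM torus are attached to each other.

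\paragraph{Flexibility results.}
There are nonisometric metrics with conjugate geodesic flows, such as Zoll metrics; see also \cite{CK}, and \cite{AM} for spheres of revolution. Theorem~\ref{thm:2} is of a different kind, since the flows themselves are not conjugate. A related smooth phenomenon was found by Eliashberg and Hofer \cite{EH}: domains with symplectomorphic interiors can have nonconjugate boundary dynamics. For smooth maps, cutting along a KAM circle and rotating one side is elementary (Section~\ref{sec:real}). The point here is that the result can be made analytic, and even Riemannian.

\paragraph{Origin of the methods.}
Invariant curves with complex rotation numbers were studied in \cite{CMS,FKT,Helfter}; we need only an elementary sectorial version. Realizing sectorial gluing data through the Newlander--Nirenberg theorem goes back to Malgrange \cite{Malgrange}. Berger \cite{Berger} constructs analytic symplectic maps by deforming the complex structure and then uniformizing the real locus; see also \cite{Delaporte}. Recovering a metric from a deformed family of holomorphic curves is the twistor method, applied to geodesic flows by LeBrun and Mason \cite{LM}.

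Our construction leaves the following question open.

\begin{question}
Does some analytic convex billiard table, or some analytic potential, have a nontrivial isospectral deformation within the class of billiards, respectively standard maps?
\end{question}

\section{An outline of the proof}\label{sec:outline}

We first deduce Theorems~\ref{thm:1} and~\ref{thm:2}. For small $K\neq0$ the standard map has rotational KAM circles, and its hyperbolic fixed point has a transverse homoclinic orbit \cite{Gelfreich}. The map commutes with $y\mapsto y+1$, so there are such orbits on both sides of each of these circles. An analytic strongly convex billiard has KAM circles near the boundary \cite{Lazutkin,FKT}. For a Baire generic table it also has transverse homoclinic points for every rational rotation number in $(0,1)$ \cite{BFLS}. Thus Theorems~\ref{thm:maps} and~\ref{thm:nontrivial}(2) give the first part of Theorem~\ref{thm:1}. The second part, and Theorem~\ref{thm:2}, follow from Theorems~\ref{thm:maps}, \ref{thm:metrics} and~\ref{thm:nontrivial}(3) once \eqref{eq:R} is verified. This is done in Proposition~\ref{prop:examples}.

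\medskip\noindent\textbf{Step 1. Integrability in a complex cone.}
The resonances near a KAM torus lie on the real axis of the transverse coordinate $r$. In a cone around the imaginary axis there are no resonances, and the dynamics is exactly invariant under translations of the angles.

\medskip\noindent\textbf{Step 2. Regluing.}
We cut along $\Re r=0$ and translate the right half by $\tau$. The result is again a complex manifold with a holomorphic dynamical system. Its real locus carries the old dynamics on each side of the torus.

\medskip\noindent\textbf{Step 3. Uniformization.}
For maps, we identify the new real locus with the standard analytic annulus. For metrics, we close off the cut in the complex domain. The complexified fibres of the unit cotangent bundle are spheres which survive the regluing, and they define the new metric.

\medskip\noindent\textbf{Step 4. Nontriviality.}
A conjugacy between two members of the family gives a symmetry of $f$ on each side of $C$, and the two symmetries differ on $C$ by the difference of the parameters. Periodic orbits and horseshoes leave too few symmetries for this.

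\section{Notations and basic definitions}\label{sec:notation}

We put $\T_a=\{z\in\C/\Z:|\Im z|<a\}$ and $\D_b=\{z\in\C:|z|<b\}$, and we write $\PP^1$ for the Riemann sphere. The small constants $a$ and $r_0$ will be decreased finitely many times. Let
\[
 \Sigma_c=\{r\in\D_{r_0}:\ |\Re r|<c|\Im r|\}.
\]
A statement holds \emph{on $\Sigma_c$} if it holds at the points whose $r$-coordinate is in $\Sigma_c$. The average of a function $u$ over the angles is $u^*$, and $u^\bullet=u-u^*$. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on the system. We fix $N=20$.

\paragraph{Normal coordinates.}
Near a KAM circle, finitely many steps of Birkhoff's averaging give analytic symplectic coordinates in which
\begin{equation}\label{eq:nfmap}
 f(\theta,r)=\bigl(\theta+\Omega(r)+R_1(\theta,r),\ r+R_2(\theta,r)\bigr),\qquad R_1,R_2=O(r^N).
\end{equation}
Here $\Omega(0)=\omega$, $\Omega'(0)\ne0$, and all functions are real-analytic and extend holomorphically to $\T_{4a}\times\D_{r_0}$.

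For a KAM torus, use as base coordinates the angles $\theta\in\T^2$ that linearize the flow. The restriction of the Liouville form $\alpha$ to $\CL$ is invariant, hence has constant coefficients. Averaging the Hamiltonian $|\xi|_g$ by homogeneous symplectic maps gives analytic coordinates near $\CL=\{r=0\}$ in which
\begin{equation}\label{eq:nfflow}
 \alpha=\bigl(1+O(r^{N+1})\bigr)A(r)\cdot d\theta .
\end{equation}
The vectors $A(r),A'(r)\in\R^2$ are independent because $\alpha$ is a contact form. The geodesic vector field is proportional to
\[
 X=\partial_{\theta_2}+(\Omega(r)+R_1)\partial_{\theta_1}+R_2\,\partial_r,\qquad \Omega=-A_2'/A_1',\qquad R_1,R_2=O(r^N),
\]
and $\Omega'(0)\ne0$ by the strict convexity of the unit circles of $g$. The return map $f$ to $\{\theta_2=0\}$ again has the form \eqref{eq:nfmap} and preserves an analytic area form.

We call these \emph{normal coordinates}. We write $\rho_\tau$ for the translation of $\theta$, or of $\theta_1$, by $\tau$.

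\paragraph{Three classical theorems.}
\begin{enumerate}[(A)]
\item An almost complex structure of class $\CC^{11}$ with vanishing Nijenhuis tensor has holomorphic charts of class $\CC^{10}$ (Newlander--Nirenberg; see \cite{Webster}).
\item Analytic maps between real-analytic manifolds are dense in the strong $\CC^k$ topology (Grauert, Morrey, Whitney; see \cite[Ch.~2, Theorem 5.1]{Hirsch}).
\item A smooth rational curve with trivial normal bundle in a complex manifold has a neighbourhood biholomorphic to the product of $\PP^1$ with a ball, in which the curve is a fibre (a case of Kodaira's theorem \cite{Kodaira}).
\end{enumerate}
We also use that the fixed set of an antiholomorphic involution is a real-analytic manifold, on which holomorphic objects restrict to real-analytic ones.

\section{Sectorial coordinates}\label{sec:sect}

\begin{proposition}\label{prop:sect}
On a complex neighbourhood of $C$, or of $\CL$, there are coordinates $(\theta,r)$ of class $\CC^{12}$ with the following properties.
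\begin{enumerate}[\rm(1)]
\item They agree with the normal coordinates where $|\Re r|\ge2|\Im r|$, and complex conjugation has its usual form in them.
\item They are holomorphic on $\Sigma_1$.
\item For a map, $f(\theta,r)=(\theta+\Omega(r),r)$ on $\Sigma_1$, and the area form there is $j(r)\,d\theta\wedge dr$ for some function $j$. For a flow, $\alpha=\wt A(r)\cdot d\theta$ on $\Sigma_1$, with $\wt A$ and $\wt A'$ independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $r\in\Sigma_3$ and put $t=|r|$, so that $|\Im\Omega(r)|\gtrsim t$. We work in the Banach algebra of functions of the angles with norm $\|u\|=\sum_k|\hat u_k|e^{4\pi a|k|}$, where $|k|$ is the $\ell^1$ norm. Let $Du=u(\cdot+\Omega(r))-u$ for a map. For a flow let $Du=Lu$, where $L=\partial_{\theta_2}+\Omega(r)\partial_{\theta_1}$. In both cases the Fourier multiplier of $D$ has modulus $\gtrsim t$ at every $k\ne0$. Hence $\|D^{-1}u\|\lesssim t^{-1}\|u\|$ whenever $u^*=0$.

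\smallskip\noindent\emph{Step 1: complex invariant tori.}
We look for $W(\theta,r)=(\theta+u,r+v)$, where $u^*=0$ and, for a flow, $u$ is added to $\theta_1$. We require
\begin{equation}\label{eq:inv}
 Du=\Omega'(r)v+Q(v)+R_1\circ W,\qquad Dv=R_2\circ W-\mu,
\end{equation}
where $Q(v)=\Omega(r+v)-\Omega(r)-\Omega'(r)v$ and $\mu$ is a constant. A solution is given by a fixed point of the map $(u,v)\mapsto(\wt u,\wt v)$ defined by
\begin{gather*}
 \wt u=D^{-1}\bigl(\Omega'(r)v+Q(v)+R_1\circ W\bigr)^\bullet,\\
 \wt v=D^{-1}(R_2\circ W)^\bullet-\Omega'(r)^{-1}\bigl(Q(v)+R_1\circ W\bigr)^* .
\end{gather*}
Expand $R_i\circ W$ in powers of $u$ and $v$, and use Cauchy's estimates on polydiscs of radii $a$ and $2t$. For $\|u\|\le a/2$ and $\|v\|\le t$, this gives $\|R_i\circ W\|\lesssim t^N$, with Lipschitz constants $O(t^N)$ in $u$ and $O(t^{N-1})$ in $v$.

Consequently, on the set $\|u\|\le t^{N-4}$, $\|v\|\le t^{N-2}$ we have $\|\wt u\|\lesssim t^{N-3}$ and $\|\wt v\|\lesssim t^{N-1}$. The map has Lipschitz constant $O(t)$ there for the norm $\|u\|+t^{-2}\|v\|$. For small $r_0$ it therefore has a unique fixed point in this set. The fixed point is holomorphic in $r$, as a locally uniform limit of iterates. By uniqueness, $W$ commutes with complex conjugation.

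\smallskip\noindent\emph{Step 2: $\mu=0$.}
For a map, \eqref{eq:inv} says that $f(W(\theta,r))=W(\theta+\Omega(r),r)+(0,\mu)$. The closed form $f^*(r\,d\theta)-r\,d\theta$ has zero period on $C$, so $r\,d\theta$ has the same integral over the loops $W(\T,r)$ and $f(W(\T,r))$. By Cauchy's theorem, it also has the same integral over $W(\T,r)$ and $W(\T+\Omega(r),r)$. Hence $\mu=0$.

For a flow, \eqref{eq:inv} says that $dW(L)=X\circ W-\mu\,\partial_r$. Since $\iota_Xd\alpha=0$, Stokes' theorem gives
\[
 0=\int_{\T^2}(W^*d\alpha)(L,\partial_{\theta_1})\,d\theta=-\mu\int_{\T^2}d\alpha(\partial_r,\partial_{\theta_1}W)\,d\theta .
\]
The last integrand is $A_1'(0)+O(t)$ and $A_1'(0)\ne0$, so again $\mu=0$.

\smallskip\noindent\emph{Step 3: the invariant forms.}
For a map, write $W^*(d\theta\wedge dr)=j\,d\theta\wedge dr$. Area preservation gives $Dj=0$, so $j$ depends only on $r$.

For a flow, $W^*d\alpha$ annihilates $L$, so it equals $\iota_L(j\,d\theta_1\wedge d\theta_2\wedge dr)$ for some $j$. It is closed, so $Dj=0$, and it is therefore independent of $\theta$. Let $\wt A(r)$ be the average of the $d\theta$-components of $W^*\alpha$. Then $W^*\alpha-\wt A\cdot d\theta$ is closed and has no periods, so it equals $d\psi$. By \eqref{eq:nfflow} and Cauchy's estimates, $\wt A-A=O(t^{N-4})$ on a slightly smaller domain. Likewise $\psi=O(t^{N-4})$, once we normalize $\psi^*\to0$ as $r\to0$. We replace $W$ by its composition with the complexified geodesic flow for time $-\psi$. Then $W^*\alpha=\wt A\cdot d\theta$, and still $W-\id=O(t^{N-4})$.

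\smallskip\noindent\emph{Step 4: cutting off.}
Let $\eta_0$ be a smooth even function equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
\[
 \wt W=\id+\eta_0\bigl(\Re r/|\Im r|\bigr)\,(W-\id),
\]
extended by the identity off $\Sigma_2$. By Cauchy's estimates, the derivatives of order $l$ of $\wt W-\id$ are $O(t^{N-4-l})$. Thus $\wt W$ is a $\CC^{12}$ diffeomorphism near $\{r=0\}$, and $\wt W^{-1}$ gives the required coordinates.
\end{proof}

We call these \emph{sectorial coordinates}. They will be used through the following observation.

\begin{lemma}\label{lem:glue}
Let $T$ and $T'$ be $\CC^k$ tensors, or maps, which agree on $\Sigma_1$. Then the object equal to $T$ for $\Re r\le0$ and to $T'$ for $\Re r>0$ is of class $\CC^k$.
\end{lemma}

\begin{proof}
The difference $T-T'$ vanishes near every point with $\Re r=0$ and $r\neq0$. By continuity, its $k$-jet vanishes on all of $\{\Re r=0\}$.
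\end{proof}

\section{Earthquakes of annulus maps: proof of Theorem~\ref{thm:maps}}\label{sec:maps}

\subsection{The real earthquake}\label{sec:real}

Let $\chi$ be a smooth function with $\chi=1$ near $0$, $\chi=0$ on $[1,\infty)$ and $\int_0^1\chi=0$. For small $\delta>0$ and $\tau\in I=(-2,2)$, define in normal coordinates
\[
 E_\tau(\theta,r)=(\theta+\tau\chi(r/\delta),\,r)\qquad\text{for }0<r<\delta,
\]
and let $E_\tau$ be the identity elsewhere. This bijection is discontinuous along $C$ for $\tau\notin\Z$. Put $G_\tau=E_\tau FE_\tau^{-1}$. Near $C$,
\begin{equation}\label{eq:G}
 G_\tau=f\quad\text{for } r\le0,\qquad G_\tau=\rho_\tau f\rho_{-\tau}\quad\text{for } r\ge0 .
\end{equation}
By \eqref{eq:nfmap}, $G_\tau$ is a diffeomorphism of class $\CC^{N-1}$. It equals $F$ outside $\{|r|<2\delta\}$. Since $E_\tau$ commutes with $(\theta,r)\mapsto(\theta+\Omega(r),r)$, we have $G_\tau-F=O(\delta^{N-3})$ in the $\CC^1$ norm, uniformly in $\tau$. We fix $\delta$ so that all $G_\tau$ lie in the prescribed neighbourhood of $F$.

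Next we check that actions are preserved. On $\A\setminus C$, $E_\tau$ is the flow of a vector field $V$ with $\iota_Vd\lambda=dH$. Since $\int_0^1\chi=0$, we can take $H$ to vanish outside $\{0<r<\delta\}$ and to tend to $0$ at $C$. Thus $E_\tau^*\lambda-\lambda=da_\tau$, where $a_\tau=\int_0^\tau(\lambda(V)+H)\circ E_s\,ds$. The function
\[
 \wt S_\tau=(S+a_\tau\circ F-a_\tau)\circ E_\tau^{-1}
\]
satisfies $d\wt S_\tau=G_\tau^*\lambda-\lambda$ off $C$, and it assigns to each periodic orbit its original action.

It remains to see that $\wt S_\tau$ is continuous across $C$. Its limit from $r<0$ is $S$. The limit of $a_\tau$ at $z\in C$ from $r>0$ is the integral of $\lambda$ along $C$ from $z$ to $\rho_\tau z$. Since $F$ commutes with the rotations of $C$, these limits satisfy $a_\tau(Fz)-a_\tau(z)=S(\rho_\tau z)-S(z)$. Hence the limit of $\wt S_\tau$ from $r>0$ is also $S$, and $\wt S_\tau$ is a generating function of $G_\tau$.

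\subsection{An invariant analytic structure}

Write $E(z,\tau)=(E_\tau z,\tau)$ and $G(z,\tau)=(G_\tau z,\tau)$.

\begin{proposition}\label{prop:structure}
There is a real-analytic structure $\mathcal A$ on $\A\times I$, $\CC^{10}$-compatible with the standard one, for which $\tau$, $d\lambda\wedge d\tau$, $G$ and $C\times I$ are analytic. Off $C\times I$, the map $E$ is an analytic diffeomorphism from the standard structure to $\mathcal A$. On the slice $\tau=0$, the structure induced by $\mathcal A$ is the standard one.
\end{proposition}

\begin{proof}
Use sectorial coordinates, and let $\tau$ range over a complex neighbourhood of $I$. Let $J$ be the complex structure of the product, and let $\Theta$ be the holomorphic extension of $d\lambda\wedge d\tau$. In our coordinates these tensors are of class $\CC^{11}$.

By Proposition~\ref{prop:sect}, the map $\Lambda(\theta,r,\tau)=(\theta+\tau,r,\tau)$ preserves $J$, $\Theta$ and $f\times\id$ on $\Sigma_1$. Define $\wh J$, $\wh\Theta$ and $\wh f$ to be these three objects for $\Re r\le0$, and their push-forwards by $\Lambda$ for $\Re r>0$. They are of class $\CC^{11}$ by Lemma~\ref{lem:glue}. Note that $f$ preserves the sign of $\Re r$, since it preserves $r$ on $\Sigma_1$ and changes $r$ by $O(r^2)$ elsewhere.

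Near each point with $r\ne0$, the new objects are a diffeomorphic image of the old ones. Hence, away from $\{r=0\}$, the Nijenhuis tensor of $\wh J$ vanishes, and $\tau$, $\wh\Theta$, $\wh f$ satisfy the Cauchy--Riemann equations for $\wh J$. By continuity this is true everywhere. By (A), $\wh J$ is a complex structure for which $\tau$, $\wh\Theta$ and $\wh f$ are holomorphic. Along $\{r=0\}$ we have $\wh J=J$, so this set is a complex submanifold. The slice $\tau=0$ keeps its complex structure because $\Lambda$ is the identity on it.

Complex conjugation is antiholomorphic for $\wh J$. Its fixed set is a neighbourhood of $C\times I$ in $\A\times I$, which thus acquires an analytic structure. There $\wh f=G$ and $\wh\Theta=d\lambda\wedge d\tau$. At real points with $r\ne0$ small, $\Lambda$ or the identity coincides with $E$, so this structure agrees with the push-forward of the standard structure by $E$. We use that push-forward on the rest of $\A\times I$.
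\end{proof}

\subsection{Uniformization}

In this subsection, ``close'' and ``small'' refer to the strong topologies on $\A$, uniformly for $\tau$ near $[-1,1]$.

By (B), there is an $\mathcal A$-analytic map $(z,\tau)\mapsto\Psi_\tau(z)\in\A$ which is $\CC^3$-close to $(z,\tau)\mapsto z$. Each $\Psi_\tau$ is then a diffeomorphism. The map $\Psi_0$ is analytic in the usual sense, so after replacing $\Psi_\tau$ by $\Psi_0^{-1}\Psi_\tau$ we may assume $\Psi_0=\id$. The family $\Psi_\tau G_\tau\Psi_\tau^{-1}$ is analytic. It remains to correct the symplectic structure.

The form $\lambda_\tau=(\Psi_\tau)_*\lambda$ is $\CC^2$-close to $\lambda$. By Proposition~\ref{prop:structure}, $d\lambda_\tau=\varrho\,d\lambda$ with $\varrho(x,y,\tau)$ analytic. Therefore
\[
 \lambda_\tau-\lambda=\Bigl(\int_0^y(\varrho-1)\,dy+c(\tau)\Bigr)dx+d\phi_\tau,
\]
where $\phi$ is of class $\CC^4$ in all variables and $\phi_0=0$. The function $c$ is analytic. Indeed, it can be computed by integrating over a horizontal circle near an end of $\A$, where $\mathcal A$ is standard and $\lambda_\tau$ is analytic.

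Approximate $\phi_\tau$ by an analytic family, and subtract its value at $\tau=0$. Substituting it in the formula above, we get an analytic, $\CC^2$-small family of forms $\gamma_\tau$, with $\gamma_0=0$, such that $\lambda+\gamma_\tau-\lambda_\tau$ is exact.

We now apply Moser's argument. For $0\le s\le1$, define the vector field $V_s$ by $\iota_{V_s}d(\lambda+s\gamma_\tau)=-\gamma_\tau$. It is analytic and $\CC^1$-small, so its flow exists up to time one. The time-one map $m_\tau$ is analytic in all variables and $\CC^1$-close to the identity, and $m_\tau^*(\lambda+\gamma_\tau)-\lambda$ is exact. Hence $\Phi_\tau=m_\tau^{-1}\Psi_\tau$ satisfies $\Phi_\tau^*\lambda-\lambda=db_\tau$ for some function $b_\tau$. Put
\begin{gather*}
 F_\tau=\Phi_\tau G_\tau\Phi_\tau^{-1},\qquad h_\tau=\Phi_\tau E_\tau,\qquad C_\tau=\Phi_\tau(C),\\
 S_\tau=(\wt S_\tau+b_\tau\circ G_\tau-b_\tau)\circ\Phi_\tau^{-1}.
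\end{gather*}
By Proposition~\ref{prop:structure}, $F_\tau$, $h_\tau$ and $C_\tau$ are analytic families. The circles $C$ and $C_\tau$ contain no periodic points, so $h_\tau$ is a bijection between the periodic orbits. It preserves their multipliers and actions, and it preserves rotation numbers by continuity in $\tau$.

Finally, $dS_\tau$ is an analytic family, so $S_\tau$ is one up to an additive function of $\tau$. That function is analytic too, because periodic orbits exist (Lemma~\ref{lem:loop}), move analytically and have constant action. This proves Theorem~\ref{thm:maps}.\qed

\section{Earthquakes of metrics: proof of Theorem~\ref{thm:metrics}}\label{sec:metrics}

Choose an analytic orthonormal coframe $(e^1,e^2)$ of $g$, and put $\beta^\pm=(e^1\pm ie^2)/2$. We identify $M$ with $\T^2\times\{|\zeta|=1\}$ so that
\[
 \alpha=\zeta^{-1}\beta^++\zeta\beta^-,\qquad g=4\beta^+\beta^- .
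\]
Let $Z$ be the product of a small complex neighbourhood of $\T^2$ with $\PP^1$. The form $\alpha$ extends meromorphically to $Z$, with simple poles along $\zeta=0$ and $\zeta=\infty$. The involution $\iota(b,\zeta)=(b,-\zeta)$ satisfies $\iota^*\alpha=-\alpha$, and $M$ is the fixed set of $\kappa(b,\zeta)=(\bar b,1/\bar\zeta)$.

Let $\CZ$ be a small neighbourhood of $\T^2\times\PP^1\times\{0\}$ in $Z\times\C$, with last coordinate $\tau$. We let $\iota$ fix $\tau$ and $\kappa$ conjugate it. We regard $\alpha$ as a form on the slices $\tau=\mathrm{const}$; equivalently, we work with $\alpha\wedge d\tau$.

\subsection{Closing off the cut}

Use sectorial coordinates near $\CL$. Since $\CL$ is transverse to the fibres, we have $|\Im\theta|\lesssim r_0$ on the part of $\T^2\times\PP^1$ lying in the coordinate domain. So, for small $r_0$, a modification supported in a compact subset of $\{|r|<r_0\}$ is well defined on $\CZ$.

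Let $w=ir_0/2$, let $\sigma$ be the segment $[-w,w]$, and let $\Delta_\pm\subset\Sigma_1$ be the discs of radius $r_0/8$ around $\pm w$. Put $e=(1,0)$ and $\wt A^\perp=(-\wt A_2,\wt A_1)$. The vectors $\wt A^\perp(w)$ and $(\wt A^\perp)'(w)$ span $\C^2$. Hence, by choosing $m_1,m_2\in\C$, we can give
\[
 \Bigl(\frac{m_1}{r-w}+\frac{m_2}{(r-w)^2}\Bigr)\wt A^\perp(r)
\]
any residue at $w$. Choose them so that a primitive $s_+$ of this function on $\Delta_+\setminus\sigma$ jumps by $e$ when $\sigma$ is crossed from left to right. Note that
\begin{equation}\label{eq:contact}
 \wt A\cdot s_+'=0 .
\end{equation}
A partition of unity gives a smooth function $s:\D_{r_0}\setminus\sigma\to\C^2$, with $s(\bar r)=\overline{s(r)}$, such that:
\begin{enumerate}[(i)]
\item $s=s_+$ on $\Delta_+\setminus\sigma$, and $s=0$ near $\partial\D_{r_0}$;
\item $s-e\,\mathbf 1_{\{\Re r>0\}}$ extends smoothly across $\sigma\setminus\{\pm w\}$ and vanishes near $r=0$.
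\end{enumerate}

Put $\Lambda(\theta,r,\tau)=(\theta+\tau s(r),r,\tau)$. Let $\wh J$ and $\wh\alpha$ be the push-forwards by $\Lambda$ of the complex structure and of $\alpha$. We use this definition off $\sigma$ and outside the discs of radius $r_0/16$ around $\pm w$, where $s$ is bounded. These tensors extend over the whole disc $\D_{r_0}$, for three reasons.
\begin{itemize}
\item On $\Delta_\pm\setminus\sigma$, the map $\Lambda$ is holomorphic and, by \eqref{eq:contact}, preserves $\alpha\wedge d\tau$. There the new tensors equal the old ones, and we extend them over $\Delta_\pm$ by the old ones.
\item Along the rest of $\sigma\setminus\{0\}$, the two branches of $\Lambda$ differ by the translation $\theta\mapsto\theta+\tau e$, which preserves the old tensors on $\Sigma_1$.
\item Near $r=0$, Lemma~\ref{lem:glue} applies.
\end{itemize}

We perform the $\iota$-symmetric modification near $-\CL$ and change nothing elsewhere. As in Proposition~\ref{prop:structure}, $\wh J$ is a complex structure on $\CZ$, and the slice $\tau=0$ keeps its structure. The function $\tau$ and the involution $\iota$ are holomorphic, and $\kappa$ is antiholomorphic. The form $\wh\alpha$ is odd under $\iota$ and holomorphic away from the hypersurfaces $H_0=\{\zeta=0\}$ and $H_\infty=\{\zeta=\infty\}$. Near these hypersurfaces nothing has changed.

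For small real $\tau$, the restriction of $\wh\alpha$ to $M\times\{\tau\}$ is a contact form $\alpha_\tau$ of class $\CC^{11}$. Off $\pm\CL$ it is the push-forward of $\alpha$ by the restriction $E_\tau$ of $\Lambda$. By (ii), the return map of its Reeb flow near $\CL$ is exactly the map $G_\tau$ of \eqref{eq:G}.

\subsection{Recovering the metric}

For $b\in\T^2$, the sphere $\{b\}\times\PP^1\times\{0\}$ is a $\wh J$-holomorphic curve. Its normal bundle in the slice $\tau=0$ is trivial. Its normal bundle in $\CZ$ is therefore an extension of trivial bundles, and it is trivial because $H^1(\PP^1,\mathcal O)=0$.

By (C), each of these spheres has a neighbourhood of the form $\PP^1\times\text{ball}$. The only compact connected curves in such a product are the fibres. Hence the local fibrations agree on overlaps, and $\iota$ and $\kappa$ send fibres to fibres. After shrinking $\CZ$, we obtain a holomorphic $\PP^1$-bundle $\pi:\CZ\to\CB$ extending the original one at $\tau=0$. The function $\tau$ is constant on its fibres.

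The hypersurfaces $H_0$ and $H_\infty$ are sections of $\pi$. Locally over $\CB$, choose a fibre coordinate $\zeta'$ with its zero on $H_0$ and its pole on $H_\infty$. The fixed set of $\iota$ is $H_0\cup H_\infty$, so $\iota$ preserves every fibre and acts on it by $\zeta'\mapsto-\zeta'$.

The restriction of $\wh\alpha$ to a fibre has at most simple poles at $0$ and $\infty$, so it is a multiple of $d\zeta'/\zeta'$. That form is even under $\iota$, while $\wh\alpha$ is odd. Thus $\wh\alpha$ vanishes on the fibres. Its coefficients in base coordinates are then odd functions of $\zeta'$ with at most simple poles at $0$ and $\infty$. Therefore
\begin{equation}\label{eq:newalpha}
 \wh\alpha=\zeta'^{-1}\beta_\tau^++\zeta'\beta_\tau^-,
\end{equation}
where $\beta^\pm_\tau$ are holomorphic forms on the slices of $\CB$, depending holomorphically on $\tau$.

The involution $\kappa$ descends to $\CB$. Its fixed set is an analytic manifold on which $\tau$ is a submersion, and its slice at $\tau=0$ is $\T^2$. For small real $\tau$ the slices $B_\tau$ therefore form an analytic family of tori. We identify them with $\T^2$ using $\CB\simeq H_0$ and the map $b\mapsto\Re b$.

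On a fibre over $B_\tau$, the involution $\kappa$ exchanges $0$ and $\infty$ and, by continuity from $\tau=0$, has fixed points. After an analytic rescaling of $\zeta'$, it is $\zeta'\mapsto1/\bar\zeta'$. The circles $|\zeta'|=1$ make up $M\times\{\tau\}$, where $\wh\alpha$ is real. Hence $\beta_\tau^-=\overline{\beta_\tau^+}$ on $B_\tau$. The real and imaginary parts of $\beta^+_\tau$ are independent for $\tau=0$, and so for small $\tau$. It follows that
\[
 g_\tau=4\beta_\tau^+\beta_\tau^-
\]
is an analytic family of Riemannian metrics with $g_0=g$. It does not depend on the choice of $\zeta'$.

By \eqref{eq:newalpha}, sending $z\in M\times\{\tau\}$ to the covector $\wh\alpha_z\in T^*_{\pi(z)}B_\tau$ defines a diffeomorphism $\Phi_\tau:M\to M_\tau$ which carries $\alpha_\tau$ to the Liouville form. The map $h_\tau=\Phi_\tau E_\tau$ is analytic off $\pm\CL$, because $\Lambda$ is holomorphic from the old structure to the new one. We put $\CL_\tau=\Phi_\tau(\CL)$. This proves Theorem~\ref{thm:metrics}.\qed

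\section{Nontriviality: proof of Theorem~\ref{thm:nontrivial}}\label{sec:nontrivial}

The maps $\Phi_\tau$ form a $\CC^1$ family of diffeomorphisms. We may therefore replace $F_\tau$ by $G_\tau$, and the geodesic flow of $g_\tau$ by the Reeb flow of $\alpha_\tau$. We work in normal coordinates.

\subsection{Periodic orbits near the circle}

Put $\eps_n=|\omega-p_n/q_n|\le q_n^{-2}$. Let $P_n$ be the set of points of the $(p_n,q_n)$-periodic orbits of $f$ contained in a fixed small neighbourhood of $C$.

\begin{lemma}\label{lem:loop}
For large $n$ the following statements hold.
\begin{enumerate}[\rm(1)]
\item There is a holomorphic function $\Gamma_n$ on $\T_a$, with $|\Gamma_n|\le1$, such that $\theta$ maps $P_n$ bijectively onto the set of real zeros of $\Gamma_n$.
\item The set $P_n$ is nonempty. It lies within $O(\eps_n)$ of $C$, on a side which alternates with the parity of $n$.
\item The $\theta$-coordinates of the points of one orbit in $P_n$ are at least $1/(2q_n)$ apart.
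\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $n$. Define $r_*$ by $\Omega(r_*)=p/q$; then $|r_*|$ is comparable to $\eps$. For $\theta\in\T_a$, $r=O(\eps)$ and $j\le q$, induction on $j$ in \eqref{eq:nfmap} gives
\begin{equation}\label{eq:iter}
 f^j(\theta,r)=\bigl(\theta+j\Omega(r)+O(q^2\eps^N),\ r+O(q\eps^N)\bigr).
\end{equation}
By Rouch\'e's theorem, the disc $|r-r_*|<|r_*|/2$ contains a unique $r=\gamma(\theta)$ for which the lifted first component of $f^q(\theta,r)$ is $\theta+p$. Moreover $\gamma=r_*+O(q\eps^N)$. Define $\Gamma$ by
\[
 f^q(\theta,\gamma(\theta))=(\theta+p,\ \gamma(\theta)+\Gamma(\theta)).
\]
Since $f$ preserves both area and $C$, the real graph of $\gamma$ meets its image under $f^q$. So $\Gamma$ has a real zero.

Conversely, along an orbit in $P$ the coordinate $r$ has constant sign, and the increments $\Omega(r)+R_1-\omega$ have that sign times the sign of $\Omega'(0)$. Their moduli are comparable to $|r|$ and have average $\eps$. Some point of the orbit therefore has $r=O(\eps)$. By \eqref{eq:iter}, the whole orbit has $r=r_*+O(q\eps^N)$, and so it lies on the graph of $\gamma$. The remaining claims follow from \eqref{eq:iter}.
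\end{proof}

\begin{lemma}\label{lem:unique}
Let $\gamma:\T\to\A$ be continuous and sufficiently close to the inclusion of $C$, and suppose that $G_\tau(\gamma(\theta))=\gamma(\theta+\omega)$. Then $\gamma(\T)=C$. The analogous statement holds for maps $\T^2\to M$ which are close to the inclusion of $\CL$ and carry the linear flow to the Reeb flow of $\alpha_\tau$.
\end{lemma}

\begin{proof}
The image is a minimal set. If it is not $C$, it lies strictly on one side of $C$. The increments of $\theta$ along it then differ from $\omega$ by amounts of constant sign that are bounded away from zero. But their average is $\omega$, because $\gamma$ is close to the inclusion. For flows, the same argument applies to the slope $d\theta_1/d\theta_2$.
\end{proof}

\subsection{Proof of parts (1) and (2)}

\paragraph{Part (1).}
Let $k_\tau$ be a continuous family of conjugacies from $f$ to $G_\tau$, defined near $C$, with $k_0=\id$. In the case of flows, such a family is obtained for small $\tau$ by projecting the given conjugacies to the section along the flow.

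If $z$ is a periodic point, then $\tau\mapsto E_\tau^{-1}k_\tau(z)$ is a continuous path of periodic points of $f$ with the same period. If $z$ is isolated, this path is constant, so $k_\tau(z)=E_\tau(z)$. The isolated periodic points on either side accumulate on a nonempty closed invariant subset of $C$, hence on all of $C$. Taking limits from the two sides gives $k_\tau|_C=\id$ and $k_\tau|_C=\rho_\tau$. This is impossible for $\tau\notin\Z$.

\paragraph{Part (2).}
Suppose that uncountably many $F_\tau$ are analytically conjugate to one map. Composing these conjugacies with $\Phi_\tau$ gives homeomorphisms $k_\tau$ which conjugate $G_\tau$ to that map, and for which $k_\tau E_\tau$ is analytic off $C$. The homeomorphism group of $\A$ is a separable metrizable group in the compact-open topology. Hence there are distinct parameters $\tau_n\to\tau_*$ with $k_{\tau_*}^{-1}k_{\tau_n}\to\id$.

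By Lemma~\ref{lem:unique}, $k_{\tau_*}^{-1}k_{\tau_n}$ preserves $C$ for large $n$. The maps
\[
 \ell_n=E_{\tau_*}^{-1}k_{\tau_*}^{-1}k_{\tau_n}E_{\tau_n}
\]
are thus analytic on $\A\setminus C$. They commute with $F$ and converge to the identity on compact subsets.

Each component of $\A\setminus C$ contains a horseshoe. For large $n$ and any $z$ in this horseshoe, the full orbit of $\ell_n(z)$ stays uniformly close to that of $z$. By hyperbolicity, $\ell_n(z)=z$. Every point of a horseshoe is accumulated by the horseshoe in both the stable and the unstable direction. So a smooth function vanishing on the horseshoe has vanishing differential there, and by induction all its derivatives vanish there. By analyticity, $\ell_n=\id$ on both components.

It follows that $k_{\tau_*}^{-1}k_{\tau_n}=E_{\tau_*}E_{\tau_n}^{-1}$ off $C$. The left side is continuous across $C$. The right side is not, when $0<|\tau_n-\tau_*|<1$. This is a contradiction.

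\subsection{Proof of part (3)}

Let $B_+$, respectively $B_-$, be the set of $s\in\T$ for which $\rho_s|_C$ extends to a Lipschitz germ that commutes with $f$ and maps $\{r\ge0\}$, respectively $\{r\le 0\}$, into itself.

\begin{lemma}\label{lem:dim}
Under \eqref{eq:R}, each of $B_\pm$ is contained in a countable union of sets of upper box dimension zero.
\end{lemma}

\begin{proof}
Fix a side, and consider only the indices $n$ for which $P_n$ lies on that side. Choose $z_n\in P_n$ and put $Y_n=\theta(P_n)-\theta(z_n)$. Let $k$ be a germ as above extending $\rho_s$. For large $n$ it maps $P_n$ into $P_n$, and $k(z_n)$ is within $O(\eps_n)$ of $(\theta(z_n)+s,0)$. Hence, for some integers $l$ and $m$, the point $s$ belongs to
\[
 B=\{s\in\T:\ \dist(s,Y_n)\le l\eps_n\ \text{ for all }n\ge m\}.
\]

Let $M_n$ be the number of points of $Y_n$ within $l\eps_n$ of $B$. For large $n$, let $j$ be the least of our indices with $q_j^2\ge q_n$. Then $j\ge m$, and $q_j\le q_n^{2/3}$ by \eqref{eq:R}. Each point counted by $M_n$ is within $2l\eps_j\le2l/q_n$ of a point counted by $M_j$. By Lemma~\ref{lem:loop}(3), an arc of length $4l/q_n$ contains at most $(8l+1)\nu_n$ points of $Y_n$. Thus
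\[
 M_n\le(8l+1)\,\nu_nM_j .
\]
The number $d=\limsup\log M_n/\log q_n$ is finite because $M_n\le q_n\nu_n$. The last inequality and \eqref{eq:R} give $d\le\frac23d$, so $M_n\le q_n^{o(1)}$. The set $B$ is covered by $M_n$ arcs of length $2l\eps_n$. Since $\eps_n=q_n^{-2+o(1)}$ and $q_{n+2}=q_n^{1+o(1)}$, its upper box dimension is zero.
\end{proof}

Upper box dimension is subadditive under sums of sets. Therefore
\[
 \mathcal E=\{\tau\in\R:\ \tau\bmod1\in B_+-B_-\}
\]
has Hausdorff dimension zero.

Let $k$ be a bi-Lipschitz germ which preserves $C$ and conjugates $G_\tau$ to $G_{\tau'}$. Its restriction to $C$ commutes with an irrational rotation, so it is some $\rho_s$. The germ $k$ preserves the rotation numbers of periodic orbits near $C$, and hence the sides of $C$, by Lemma~\ref{lem:loop}. By \eqref{eq:G}, $k$ commutes with $f$ on $\{r\le0\}$, and $\rho_{-\tau'}k\rho_\tau$ commutes with $f$ on $\{r\ge0\}$. Thus $s\in B_-$ and $s+\tau-\tau'\in B_+$, so that
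\begin{equation}\label{eq:E}
 \tau-\tau'\in\mathcal E .
\end{equation}

The same conclusion holds for a bi-Lipschitz conjugacy of flows that preserves $\CL$. Indeed, it acts trivially on $H_1(\CL)$, since it fixes a frequency vector of irrational slope. So it lifts to the cyclic cover of a neighbourhood of $\CL$ on which $\theta_2$ is real-valued. On the orbit space of that cover it induces a bi-Lipschitz conjugacy of the return maps. This proves the statement for germs.

For the global statement, fix a conjugacy class. For each $\tau$ in it, choose a locally bi-Lipschitz conjugacy $k_\tau$ to a fixed representative. The maps $k_\tau|_C$ lie in a separable metric space, and by Lemma~\ref{lem:unique} their image is locally constant on this set of maps. So $k_\tau(C)$ takes only countably many values. Two parameters giving the same value satisfy \eqref{eq:E}. Hence the class is contained in countably many translates of $\mathcal E$. For flows, replace $C$ by $\CL$.\qed

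\section{Verification of the hypotheses}\label{sec:examples}

\begin{lemma}\label{lem:isolated}
If $V$ is a nonconstant real trigonometric polynomial, then every periodic point of $(x,y)\mapsto(x+y+V'(x),\,y+V'(x))$ is isolated. Hence Theorem~\ref{thm:nontrivial}(1) applies to each of its KAM circles.
\end{lemma}

\begin{proof}
Otherwise, for some $p$ and $q$, the analytic subset of $\C^q$ defined by
\[
 x_{j+1}-2x_j+x_{j-1}=V'(x_j),\qquad x_{j+q}=x_j+p,
\]
has an irreducible component of positive dimension. Such a component is unbounded. Since $|V'(z)|$ grows exponentially with $|\Im z|$, we have $|\Im x|\lesssim\log(2+|x|)$ on it. The function $\exp(-\sum x_j^2)$ thus tends to zero at infinity on the component, while it vanishes nowhere. This contradicts the maximum principle. The last assertion follows from Lemma~\ref{lem:loop}.
\end{proof}

\begin{proposition}\label{prop:examples}
Let $\omega$ satisfy the first condition in \eqref{eq:R}. For almost every sufficiently small real $K$, the second condition holds for:
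\begin{enumerate}[\rm(a)]
\item the KAM circle of rotation number $\omega$ of the standard map \eqref{eq:std};
\item the KAM torus of slope $\omega$ of the metric $(1+K\varphi)(dx_1^2+dx_2^2)$, where $\varphi$ is any real-analytic function with $|\hat\varphi_k|\ge e^{-c|k|}$ for some $c>0$ and all $k\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases the KAM circle or torus depends holomorphically on $K$ in a disc $\D_{K_0}$, with $K_0<1$ \cite{Moser}. The same is then true of the normal coordinates, with uniform bounds after decreasing $K_0$. At $K=0$ we take the angles to be the original ones, and $r$ to be a function of the momentum. The construction in Lemma~\ref{lem:loop} gives holomorphic functions $\Gamma_n(\theta,K)$ on $\T_a\times\D_{K_0}$, bounded by $1$.

Write $(p,q)=(p_n,q_n)$, and let $\wh\Gamma_n(K)$ be the $q$-th Fourier coefficient of $\Gamma_n$. We claim that
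\begin{equation}\label{eq:lead}
 \wh\Gamma_n(K)=c_nK^l+O(K^{l+1}),\qquad |c_n|\ge e^{-c'q},
\end{equation}
with $l=q$ in case (a), $l=1$ in case (b), and $c'$ independent of $n$.

\smallskip\noindent\emph{Case (a).}
We look for a solution of $x_{j+1}-2x_j+x_{j-1}=K\sin2\pi x_j$ of the form
\[
 x_j=t+jp/q+u(t+jp/q),\qquad u=\sum_{i=1}^qK^iu_i,
\]
where $u_i$ is an odd trigonometric polynomial of degree at most $i$. The second difference multiplies $e^{2\pi ikt}$ by $-D_k$, where $D_k=4\sin^2(\pi kp/q)$ lies in $(0,4]$ for $q\nmid k$. The equation can thus be solved through order $K^q$, except for the harmonics $\pm q$ at order $K^q$. These leave an error $K^q\mathcal R(t)$, where $\mathcal R(t)=c_*e^{2\pi iqt}+\bar c_*e^{-2\pi iqt}$.

The true orbit with the same initial point therefore returns after $q$ steps up to $O(K^q)$, and its $y$-coordinate changes by $qK^q\mathcal R(t)+O(K^{q+1})$. Moving the initial point by $O(K^q)$ does not affect this leading term, because $y$ is conserved at $K=0$. Neither does the passage to normal coordinates, which are $(x,y-\omega)+O(K)$. Hence $\Gamma_n(\theta,K)=qK^q\mathcal R(\theta)+O(K^{q+1})$.

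The terms $K^ie^{2\pi i\,it}$, whose harmonic equals their order $i$, satisfy a closed recursion. Write their sum in $2\pi\sqrt{-1}\,u$ as $U=\sum U_i\xi^i$, where $\xi=-\pi Ke^{2\pi\sqrt{-1}\,t}$. Let $b_i$ be the coefficient of $\xi^i$ in $e^U$. The equation gives $D_iU_i=b_{i-1}$ for $i<q$. All these coefficients are positive, and $b_i\ge U_i\ge b_{i-1}/4$. Therefore $|c_*|=\frac12\pi^{q-1}b_{q-1}\ge\frac12(\pi/4)^{q-1}$, which proves \eqref{eq:lead}.

\smallskip\noindent\emph{Case (b).}
At $K=0$ all geodesics of slope $p/q$ are closed. To first order in $K$, the momentum $\xi_1$ changes along one of them by
\[
 \frac K2\sqrt{1+p^2/q^2}\int_0^q\partial_1\varphi(\theta+tp/q,\,t)\,dt .
\]
As in case (a), this is the first-order term of $\Gamma_n$, up to the factor $dr/d\xi_1$, which is bounded away from zero. The $q$-th Fourier coefficient of the integral is $2\pi iq^2\hat\varphi_{(q,-p)}$, and \eqref{eq:lead} follows.

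\smallskip\noindent\emph{Conclusion.}
By \eqref{eq:lead} and the maximum principle,
\[
 \psi_n(K)=-\log\bigl|(K_0/K)^l\,\wh\Gamma_n(K)\bigr|
\]
is a nonnegative superharmonic function on $\D_{K_0}$ with $\psi_n(0)\lesssim q_n$. The Riesz representation and Harnack's inequality give
\[
 \int_{-K_0/2}^{K_0/2}\psi_n\,dK\lesssim\psi_n(0)\lesssim q_n .
\]
By the Borel--Cantelli lemma, almost every $K$ in this interval satisfies $\psi_n(K)\le n^2q_n$ for all large $n$. For such $K\ne0$ and large $n$,
\[
 \max_\T|\Gamma_n(\cdot,K)|\ge e^{-2n^2q_n}.
\]
Since $|\Gamma_n|\le1$ on $\T_a$, Jensen's formula bounds the number of real zeros of $\Gamma_n(\cdot,K)$ by $O(n^2q_n)$. Thus $\nu_n\lesssim n^2$. As $q_n$ grows at least exponentially, $\log\nu_n/\log q_n\to0$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:1} and~\ref{thm:2}.

\end{document}
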